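\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\pv}{\mathrm{p.v.}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ran}{ran}
\newcommand{\step}[1]{\medskip\noindent{\it #1}}

\begin{document}

\title[Free energy expansion of the Heisenberg spin chain]{Low-temperature expansion of the free energy of the quantum Heisenberg spin chain}
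\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the first three terms of the low-temperature expansion of the free energy of the ferromagnetic Heisenberg chain, for every spin $S\geq 1/2$, with a remainder of order $T^{3-o(1)}$. The second term is $T^2/(4S^2)$. It is absent in conventional spin-wave theory and was predicted by Takahashi. The third term, of order $T^{5/2}$, is obtained in closed form and differs from the prediction of Takahashi's modified spin-wave theory. The main tool is a coupling argument based on rotation invariance. It shows that chains slightly longer than the thermal wavelength determine the free energy to all orders in $T$.
\end{abstract}

\maketitle

\section{Introduction}

Spin-wave theory describes the Heisenberg ferromagnet at low temperature $T$ as a dilute gas of bosons, the magnons. That the ideal Bose gas gives the leading term of the free energy is now known in all dimensions. This was shown by Correggi, Giuliani and Seiringer \cite{CGS} for $d=3$, with a proof that extends to $d>3$, by Napi\'orkowski and Seiringer \cite{NS} for $d=1$, and by Klippel \cite{K1,K2} for $d=2$, where the upper bound is from \cite{NS}. For recent work on the magnetization in $d\geq 3$ see \cite{OAI}.

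In three dimensions, Dyson \cite{D} found that the magnon interaction affects the free energy only at order $T^5$. In one dimension the magnon density of the ideal gas is infinite, and the ideal gas is expected to fail immediately after the leading term $T^{3/2}$. For $S=1/2$, Takahashi and Yamada \cite{TY} solved numerically the thermodynamic Bethe equations of \cite{T71}, which rest on the string hypothesis, and obtained the fit
\begin{equation}\label{fit}
f\approx -1.042\,T^{3/2}+1.00\,T^2-0.9\,T^{5/2}
\end{equation}
(see also \cite[Eq.~(3.16)]{NT}). The ideal gas has no term of order $T^2$. Takahashi \cite{T86} accounted for it by a modified spin-wave theory, in which a chemical potential forces the magnetization to vanish. This uncontrolled approximation gives a three-term expansion for every $S$. Its third coefficient for $S=1/2$ is $-1.232$. Hofmann \cite{H} computed an interaction correction of order $T^{5/2}$ by effective field theory in a magnetic field, and stressed that the field cannot be removed in his expansion.

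As far as we know, the best rigorous result for the chain is the one in \cite{NS}, which gives the leading term with a relative error $T^{1/12}$, up to logarithms. Here we prove a three-term expansion, with a relative error $T^{3/2-o(1)}$. It confirms Takahashi's second coefficient and shows that his third one is incorrect, for every $S$. For $S=1/2$ the true value of the third coefficient is $-0.9526\ldots$, in agreement with \eqref{fit}. Integrability plays no role in the proof.

\section{Model and Main Result}

Let $\vec S_x$, $x=1,\dots,L$, be spin operators of spin $S\in\{\frac12,1,\frac32,\dots\}$. We write $h_x=S^2-\vec S_x\cdot\vec S_{x+1}\geq0$ and
\[
H_L=\sum_{x=1}^{L-1}h_x,\qquad Z_L=Z_L(\beta)=\Tr e^{-\beta H_L},\qquad f(\beta,S)=-\lim_{L\to\infty}\frac{\ln Z_L}{\beta L}.
\]

\begin{theorem}\label{thm}
Let $\zeta$ be the Riemann zeta function, and set
\begin{equation}\label{fstar}
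f_*(\beta,S)=-\frac{\zeta(\frac32)}{2\sqrt\pi\,S^{1/2}}\,\beta^{-3/2}+\frac{1}{4S^2}\,\beta^{-2}
+\frac{7\zeta(\frac12)+(1-2S^2)\zeta(\frac52)}{64\sqrt\pi\,S^{7/2}}\,\beta^{-5/2}.
\end{equation}
For every $S\geq 1/2$ there is a constant $C$ such that, for all large $\beta$,
\begin{equation}\label{main}
|f(\beta,S)-f_*(\beta,S)|\leq \beta^{-3}e^{C\sqrt{\ln\beta}}.
\end{equation}
\end{theorem}

The first term in \eqref{fstar} is the result of \cite{NS}. In modified spin-wave theory the last numerator is $8\zeta(\frac12)-2S^2\zeta(\frac52)$, which is too small by $\zeta(\frac52)-\zeta(\frac12)$. The missing part is the scattering term $f_3$ in \eqref{f3} below. We expect the next term to be of order $\beta^{-3}$, and hence the last factor in \eqref{main} to be unnecessary, but we do not prove this. We make no claim of uniformity in $S$.

Constants $C,c>0$ may depend on $S$ and change from line to line, and $\beta$ is always assumed large. For a constant $b>0$ we put
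\[
\kappa=(\beta S)^{-1/2},\qquad R=e^{b\sqrt{\ln\beta}},\qquad w=\lceil R/\kappa\rceil .
\]
Thus $1/\kappa$ is the thermal wavelength. We write $X\prec Y$, or $X=\OO_\prec(Y)$, if $|X|\leq R^CY$. For operators this refers to the norm. Note that $\ln\beta\prec1$, that $R^C\kappa^c\to0$, and that $e^{-cR}$ is smaller than any power of $\kappa$.

Cutting the chain into pieces of length $w$ changes $f$ by more than the second term in \eqref{fstar}. We therefore study ratios of partition functions, in which boundary effects cancel. With $n_x=S^3_x+S$, let
\[
H_L^\D=H_L+Sn_1,\qquad Z_L^\D=\Tr e^{-\beta H_L^\D}.
\]
This describes a chain attached to a frozen down spin at $x=0$, whose right end is free. In Section~\ref{sec:short} we show by perturbation theory that $\ln(Z^\D_{2w}/Z^\D_w)=-\beta wf_*+\OO_\prec(\kappa^3)$. In Section~\ref{sec:limit} we show that $Z^\D_{L+1}/Z_L^\D$ equals $e^{-\beta f}$ up to any given power of $\beta^{-1}$, already for $L$ of order $w$. Theorem~\ref{thm} follows by combining Proposition~\ref{prop:short} with Proposition~\ref{prop:limit} for $N=3$, summed over $w\leq L<2w$.

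\section{Boson Representation and Preliminary Bounds}

We identify the spin space with the subspace $\{n_x\leq 2S \text{ for all }x\}$ of the bosonic Fock space over $\ell^2([1,L])$, and write $\cN=\sum_xn_x$. Let $J$ be the map from Fock space onto the spin space which multiplies by
$\prod_x\prod_{j=0}^{n_x-1}[1-j/(2S)]_+^{1/2}$.
It is the operator used for the trial state in \cite{NS}. It satisfies $S_x^+J=\sqrt{2S}Ja_x^\dagger$ and $S_x^-J=\sqrt{2S}J(1-\frac{n_x}{2S})a_x$. This gives the Dyson--Maleev form \cite{D,M} of the Hamiltonian,
\begin{equation}\label{DM}
H^\D_LJ=J(K+V),\qquad K=S\sum_{x=0}^{L-1}(\nabla a_x)^\dagger\nabla a_x,\qquad V=\frac12\sum_{x=1}^{L-1}a_x^\dagger a_{x+1}^\dagger(\nabla a_x)^2,
\end{equation}
where $\nabla a_x=a_{x+1}-a_x$ and $a_0=0$. The operator $V$ is not self-adjoint. On $n$-particle functions it acts as $\sum_{i<j}V_{ij}$, where
\[
(V_{12}\psi)(x_1,x_2)=\tfrac12\,\delta_{|x_1-x_2|,1}\,(\nabla_1\nabla_2\psi)(x,x),\qquad x=\min\{x_1,x_2\}.
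\]
With $M=2L+1$, the one-particle eigenfunctions of $K$ are
\[
\phi_p(x)=2M^{-1/2}\sin(px),\qquad p\in\Lambda^*=\{\pi(2k-1)/M:\ 1\leq k\leq L\},
\]
with energies $S\epsilon(p)$, $\epsilon(p)=2-2\cos p$. We write $Z^0_L=\Tr e^{-\beta K}$.

For $k=0,1$ let $\chi_k$ be the projection onto the configurations in which some pair of particles is at distance $k$. Then $V=\chi_1V$, and both $1-J^\dagger J$ and $1-JJ^\dagger$ lie between $0$ and $\chi_0$.

For an interval $I$, let $H_I$ be the sum of the $h_x$ over the bonds in $I$, and let $\cS_I$ be the projection onto maximal total spin in $I$. We use the following results from \cite[Lemmas 5.1 and 5.2 and their proofs]{NS}, the first of which goes back to \cite{CGS}:
\begin{gather}
0\leq S^2-\vec S_x\cdot\vec S_y\leq2(y-x)H_{[x,y]}\quad(x<y),\qquad H_I\geq 2S|I|^{-2}(1-\cS_I),\label{path}\\
Z_\ell(\beta)\leq(2S\ell+1)\big(1-e^{-2\beta S/\ell^2}\big)^{-\ell}.\label{Zsmall}
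\end{gather}
We also use \cite[Props. 5.3 and 5.4]{NS}: in every normalized spin state with $\cN=n$,
\begin{equation}\label{dens}
\Big\langle\sum_xn_xn_{x+1}+\sum_xn_x(n_x-1)\Big\rangle\leq Cn^2\big(L^{-1}+\langle H_L\rangle^{1/2}\big).
\end{equation}

Dropping a bond gives $Z_{L+L'}\leq Z_LZ_{L'}$, and clearly $1\leq Z^\D_L\leq Z_L$. With $\ell_0=(\beta S/\ln\beta)^{1/2}$, the bound \eqref{Zsmall} therefore yields
\begin{equation}\label{rough}
Z_\ell(\beta/2)\leq\beta\quad(\ell\leq\ell_0),\qquad \ln Z_L(\beta/2)\leq(1+2L/\ell_0)\ln\beta\quad(L\geq1).
\end{equation}
Finally, compressing the first bound in \eqref{path}, for $x=0$, to $n_0=0$ gives $Sn_y\leq2yH_L^\D$. Hence $\cN\leq CL^2H^\D_L$.

\section{Short Chains}\label{sec:short}

This section is devoted to the following statement.

\begin{proposition}\label{prop:short}
For every $b>0$ we have $\ln(Z^\D_{2w}/Z^\D_w)=-\beta wf_*(\beta,S)+\OO_\prec(\kappa^3)$.
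\end{proposition}

Throughout the proof, $w\leq L\leq 2w$ and $H=H_L^\D$. The difficulty is that $V$ is not small relative to $K$ on the lattice scale, so that the use of second-order perturbation theory has to be justified.

\step{Step 1. Energy cutoff.} Let $\gamma=S\pi^2/M^2$, so that $\kappa^2\prec\gamma$. The eigenvalues of $K$ below $2R^2/\beta$ are within $\OO_\prec(\kappa^4)$ of $\gamma\Z$. Choose $E_*\in\gamma(\Z+\frac12)$ with $|E_*-R^2/\beta|\leq\gamma$. Its distance from the spectrum of $K$ is at least $\gamma/3$. Let $P$ and $\Theta$ be the spectral projections of $K$ and $H$, respectively, onto energies below $E_*$, and let $Q=1-P$. By \eqref{rough}, and since $\cN\leq CL^2K$ and $\Tr e^{-\beta K/4}\leq e^{CR}$,
\begin{equation}\label{cut}
\Tr(1-\Theta)e^{-\beta H}+\Tr Q\cN^4e^{-\beta K}\leq e^{-R^2/3}.
\end{equation}

On the ranges of $P$ and $\Theta$ we have $\cN\leq CL^2E_*\prec1$. Until the end of Step 4 we restrict all operators to these particle numbers. In $\ran P$ each particle occupies one of $\OO_\prec(1)$ modes, and these satisfy $p\prec\kappa$, $\phi_p\prec L^{-1/2}$ and $\nabla\phi_p\prec\kappa L^{-1/2}$. Each gradient thus contributes a factor $\kappa$ to the norm, and each constraint on a difference $x_i-x_j$ contributes a factor $\kappa^{1/2}$. Hence
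\begin{equation}\label{Pb}
\chi_0P,\ \chi_1P\prec\kappa^{1/2},\qquad\chi_0\chi_1P\prec\kappa,\qquad VP\prec\kappa^{5/2},\qquad \chi_0VP,\ PVP\prec\kappa^3 .
\end{equation}
Moreover, \eqref{dens} and $\|\nabla_i\nabla_j\psi\|\leq C\|K\psi\|$ imply
\begin{equation}\label{Hb}
\chi_k(H+\kappa^2)^{-1/2}\prec\kappa^{-1/2},\qquad\chi_k\Theta\prec\kappa^{1/2},\qquad V(K+\kappa^2)^{-1}\prec1 .
\end{equation}

Suppose that $A,A'$ are self-adjoint, with spectra inside and outside a circle, respectively. Then $XA'-AX=X'$ has the unique solution
\begin{equation}\label{syl}
X=\frac1{2\pi i}\oint(z-A)^{-1}X'(A'-z)^{-1}dz .
\end{equation}
We apply this with $A,A'\geq0$ and the circles $|z|=E_*\pm\gamma/6$, in situations where both spectra have distance at least $\gamma/6$ from the circle. Then
\begin{equation}\label{syl2}
\oint\|(z-A)^{-1}\|\,|dz|\prec1,\qquad (A'+\kappa^2)(A'-z)^{-1}\prec1 .
\end{equation}

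\step{Step 2. Comparison of the low-energy spaces.} Let $W=\Theta JP$ and $\Xi=(1-\Theta)JP$.

\begin{lemma}\label{lem:W}
The map $W:\ran P\to\ran\Theta$ is bijective, and
\[
W^\dagger W-P\prec\kappa,\qquad\Xi\prec\kappa,\qquad\chi_1\Xi\prec\kappa^{3/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{DM}, $H\Xi-\Xi K=(1-\Theta)\chi_1JVP$. The adjoint of \eqref{syl}, with the smaller circle, gives
\[
(H+\kappa^2)^{1/2}\,\Xi\prec\|(H+\kappa^2)^{-1/2}\chi_1\|\,\|VP\|\prec\kappa^2 .
\]
Together with \eqref{Hb} this proves both bounds on $\Xi$. It follows that $W^\dagger W=PJ^\dagger JP-\Xi^\dagger\Xi=P+\OO_\prec(\kappa)$.

Next, $X=\Theta JQ$ satisfies $XK-HX=-\Theta\chi_1JVQ$. With the larger circle, \eqref{Hb}--\eqref{syl2} give $X\prec\kappa^{1/2}$. Hence $WW^\dagger=\Theta JJ^\dagger\Theta-XX^\dagger=\Theta+\OO_\prec(\kappa)$, and $W$ is onto.
\end{proof}

\step{Step 3. Repeated scattering.} The next lemma shows that a second application of $V$ gains another factor $\kappa$. When it acts on the same pair of particles as the first, this is due to a cancellation.

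\begin{lemma}\label{lem:u}
Let $\psi\in\ran P$ be normalized, $|z|=E_*-\gamma/6$ and $u=Q(K-z)^{-1}V\psi$. Then
\[
\|u\|\prec\kappa,\qquad\|\chi_0u\|\prec\kappa^{3/2},\qquad\|Vu\|\prec\kappa^{7/2},\qquad\|\chi_0Vu\|\prec\kappa^4 .
\]
\end{lemma}

\begin{proof}
By \eqref{Pb}, the vector $P(K-z)^{-1}V\psi$ satisfies these bounds, so we may omit $Q$. Write each $V$ as a sum over pairs, and bound $\chi_0$ by a sum over pairs. Each of the resulting $\OO_\prec(1)$ terms involves at most six particles. We expand $\psi$ in products of the $\phi_p$. There are $\OO_\prec(1)$ choices for the modes of these particles, and different modes of the remaining particles give orthogonal contributions. It thus suffices to consider the two-particle function
\[
v=(K-z')^{-1}V_{12}\,\phi_{p_1}\otimes\phi_{p_2},\qquad p_1,p_2\prec\kappa,
\]
where $z'$ is $z$ minus the energy of all other particles, and to prove the pointwise bounds
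\begin{equation}\label{point}
Lv\prec\kappa,\qquad L\nabla_1v,\ L\nabla_2v\prec\kappa^2,\qquad L(\nabla_1\nabla_2v)(x,x)\prec\kappa^3\quad(1\leq x<L).
\end{equation}
Indeed, a gradient acting on another particle gives a factor $\kappa$, so the two gradients in the second $V$ always result in $\kappa^3$. Each constraint then gives a factor $\kappa^{1/2}$, as in \eqref{Pb}. Note that $z'\prec\kappa^2$ and $|S\epsilon(p)+S\epsilon(p')-z'|\geq\gamma/6$ for $p,p'\in\Lambda^*$. Hence $p^2+p'^2\prec|S\epsilon(p)+S\epsilon(p')-z'|$.

With $y=x+\frac12$ we have $\nabla\phi_p(x)=4M^{-1/2}\sin(p/2)\cos(py)$. Put $F(y)=\nabla\phi_{p_1}(x)\nabla\phi_{p_2}(x)\prec\kappa^3$. The coefficient of $\phi_p\otimes\phi_{p'}$ in $V_{12}\phi_{p_1}\otimes\phi_{p_2}$ is
\[
s(p,p')=\frac2M\sum_{x=1}^{L-1}F(y)\Big[\cos((p-p')y)\cos\tfrac{p+p'}2-\cos((p+p')y)\cos\tfrac{p-p'}2\Big].
\]
The summand is even and $M$-periodic in $y$, and it vanishes at $y=\frac12$ and $y=\frac M2$. Therefore
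\begin{equation}\label{spp}
s(p,p')=\hat F(p-p')\cos\tfrac{p+p'}2-\hat F(p+p')\cos\tfrac{p-p'}2,
\end{equation}
where $\hat F(k)\prec\kappa^3$ is the mean of $F(y)\cos(ky)$ over a period. It vanishes unless $k\in\pm p_1\pm p_2+2\pi\Z$. In particular $s$ is supported on $p-p'\prec\kappa$, and the second term in \eqref{spp} is non-zero for only $\OO_\prec(1)$ pairs. The first two bounds in \eqref{point} now follow from $\sum_{\Lambda^*}p^{-2}\prec\kappa^{-2}$ and $\sum_{\Lambda^*}p^{-1}\prec\kappa^{-1}$.

For the last bound we use that, on the support of $s$,
\[
\frac{4\sin(p/2)\sin(p'/2)}{S\epsilon(p)+S\epsilon(p')-z'}=\frac1{2S}+\OO_\prec(\kappa^2/p^2).
\]
The error term contributes $\OO_\prec(\kappa^3)$. It remains to show that
\[
\sum_{p,p'}s(p,p')\cos(py)\cos(p'y)\prec\kappa^3,
\]
and only the first term in \eqref{spp} needs attention. For each of the at most four values of $k=p-p'$ it contributes
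\[
\tfrac12\hat F(k)\sum_q\cos q\,\big[\cos(ky)+\cos(2qy)\big],\qquad q=\tfrac12(p+p').
\]
Up to $\OO_\prec(1)$ terms, this sum is half the sum over a full grid of $M$ equally spaced points on the circle. The summand has frequencies $1$, $2x$ and $2x+2$, none of which is divisible by $M$. The full sum therefore vanishes.
\end{proof}

\step{Step 4. The effective Hamiltonian.} Let $H_{\rm eff}=W^{-1}HW$, acting on $\ran P$. Let $Y_1=PY_1Q$ be the solution of $Y_1K-KY_1=-PVQ$.

\begin{lemma}\label{lem:eff}
We have $H_{\rm eff}=KP+PVP+Y_1VP+\OO_\prec(\kappa^5)$ and $Y_1VP\prec\kappa^4$.
\end{lemma}

\begin{proof}
The operator $B=W^{-1}\Theta J$ satisfies $BP=P$ and $H_{\rm eff}B=B(K+V)$. Write $B=P+Y$ with $Y=YQ$. Multiplying by $P$ and by $Q$ from the right, we find
\begin{equation}\label{ric}
H_{\rm eff}=KP+PVP+YVP,\qquad YK-KY=-PVQ+(BVPY-YVQ).
\end{equation}
On the other hand, $B=(W^\dagger W)^{-1}\big(P-P(1-J^\dagger J)-\Xi^\dagger J\big)$. By Lemma~\ref{lem:W} and \eqref{Pb}, every vector $g$ thus satisfies
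\[
\|Yg\|\prec\kappa\|g\|+\kappa^{1/2}\|\chi_0g\|,\qquad\|Y\chi_1g\|\prec\kappa^{3/2}\|g\|+\kappa\|\chi_0g\|.
\]
It follows that $YVP\prec\kappa^4$ and $BVP\prec\kappa^3$. For $u$ as in Lemma~\ref{lem:u} it also follows that $\|Yu\|\prec\kappa^2$ and $\|YVu\|\prec\kappa^5$. We solve the second equation in \eqref{ric} by \eqref{syl} and obtain
\[
\|(Y-Y_1)V\psi\|\prec\sup_z\|BVPYu-YVu\|\prec\kappa^5 .\qedhere
\]
\end{proof}

\step{Step 5. Expansion of the trace.} Let $\langle\,\cdot\,\rangle_0$ be the Gibbs state of $K$ on the whole Fock space, and let $V(\tau)=e^{\tau K}Ve^{-\tau K}$. We claim that
\begin{equation}\label{second}
\ln Z_L^\D=\ln Z_L^0-\beta\langle V\rangle_0+\frac\beta2\int_0^\beta\big(\langle V(\tau)V\rangle_0-\langle V\rangle_0^2\big)d\tau+\OO_\prec(\kappa^3).
\end{equation}

We have $\Tr\Theta e^{-\beta H}=\Tr_{\ran P}e^{-\beta H_{\rm eff}}$, and we expand the latter in a Duhamel series around $K$. Since $\beta(H_{\rm eff}-KP)\prec\kappa$, H\"older's inequality bounds the terms of order three and higher by $\OO_\prec(\kappa^3)Z^0_L$. In an eigenbasis of $K$, with eigenvalues $e_i$, Lemma~\ref{lem:eff} and \eqref{cut} therefore give
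\begin{align*}
Z_L^\D&=Z_L^0\big(1-\beta\langle V\rangle_0+\OO_\prec(\kappa^3)\big)+\frac\beta2\sum_{e_i,e_j<E_*}\langle i|V|j\rangle\langle j|V|i\rangle\frac{e^{-\beta e_i}-e^{-\beta e_j}}{e_j-e_i}\\
&\quad+\beta\sum_{e_i<E_*<e_j}\langle i|V|j\rangle\langle j|V|i\rangle\frac{e^{-\beta e_i}}{e_j-e_i},
\end{align*}
with the usual convention if $e_i=e_j$. Here $\beta\langle V\rangle_0\prec\kappa$, and the last two terms are $\OO_\prec(\kappa^2)Z_L^0$.

If the first sum is extended to all $i,j$, that term becomes $\frac\beta2Z_L^0\int_0^\beta\langle V(\tau)V\rangle_0d\tau$. This differs from the last two terms above only by contributions carrying a Boltzmann factor of an energy above $E_*$. Since $\|V\|\leq Cn^2$ on $n$-particle states, their total is at most $\beta^C\Tr Q\cN^4e^{-\beta K}$, which is negligible by \eqref{cut}. Taking the logarithm proves \eqref{second}. We have also shown that $Z_L^\D/Z_L^0\to1$.

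\step{Step 6. Final estimate.} We evaluate \eqref{second} by Wick's rule. Let
\[
g_\tau(p)=\frac{e^{-\tau S\epsilon(p)}}{1-e^{-\beta S\epsilon(p)}},\qquad\nu=g_\beta,\qquad F_\tau(p)=(e^{ip}-1)g_\tau(p)\qquad(0\leq\tau\leq\beta).
\]
Every annihilation operator in $V$ carries a gradient. The only contractions are therefore
\[
\langle\nabla a_y(\tau)\,a_x^\dagger\rangle_0=D_\tau(y,x),\qquad\langle a^\dagger_x(\tau)\nabla a_y\rangle_0=D_{\beta-\tau}(y,x),
\]
where
\[
D_\tau(y,x)=d_\tau(y-x)-d_\tau(y+x),\qquad d_\tau(r)=\frac1M\sum_{p\in(-\pi,\pi]:\ e^{iMp}=-1}F_\tau(p)e^{ipr}.
\]

Consider the strip $|\Im p|\leq\kappa$. There $|\beta S\epsilon(p)|\leq5+o(1)<2\pi$ if $|\Re p|\leq2\kappa$, and $\Re\beta S\epsilon(p)\geq3-o(1)$ if $2\kappa\leq|\Re p|\leq\pi$. Hence the only singularity of $F_\tau$ in the strip, modulo $2\pi$, is a simple pole at $0$ with residue $i\kappa^2$, and $|F_\tau|\leq C$ on the boundary. Let $\int_\pm$ denote integration over $[-\pi,\pi]\pm i\kappa$, and put
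\[
D^\pm_\tau(r)=\int_\pm F_\tau(p)e^{ipr}\frac{dp}{2\pi}.
\]
Then $|D_\tau^\pm(r)|\leq Ce^{\mp\kappa r}$ and $D^+_\tau-D^-_\tau=\kappa^2$. The residue theorem gives
\[
d_\tau(r)+\frac{\kappa^2}2=\Big(\int_+-\int_-\Big)\frac{F_\tau(p)e^{ipr}}{1+e^{iMp}}\frac{dp}{2\pi}=D^+_\tau(r)-D_\tau^-(r-M)+\OO(e^{-\kappa L})
\]
for $-L\leq r\leq M$. Consequently
\begin{equation}\label{images}
D_\tau(y,x)=D^+_\tau(y-x)-D^+_\tau(y+x)+D^-_\tau(y+x-M)+\OO(e^{-\kappa L}).
\end{equation}
In particular, $|D_\tau(y,x)|\leq C\min\{1,e^{-\kappa(y-x)}\}$.

The decay in one direction is enough. A connected diagram with vertices at $x$ and $x'$ has lines in both directions, so it is bounded by $\beta^Ce^{-\kappa|x-x'|}$. Up to errors $\beta^Ce^{-cR}$, we may thus assume $|x-x'|\leq L/8$ and argue as follows. If $x\leq L/2$, the third term in \eqref{images} can be dropped, and the others do not depend on $L$. If $x>L/2$, the second term can be dropped, and the others are unchanged when $x$, $y$ and $L$ all increase by one. Passing from $L$ to $L+1$ therefore amounts to adding one value of $x$ in the middle of the chain, where only the first term in \eqref{images} matters.

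It follows that the two terms involving $V$ in \eqref{second} increase by $-\beta(f_1+f_2+f_3)+\OO(\beta^Ce^{-cR})$ when $L$ increases by one, where
\begin{align}
f_1&=D^+_\beta(0)D^+_\beta(-1),\nonumber\\
f_2&=-\frac\beta2\int_+\Big[\big(D^+_\beta(-1)+D^+_\beta(0)e^{-ip}\big)(e^{ip}-1)\Big]^2\nu(1+\nu)\frac{dp}{2\pi},\label{f2}\\
f_3&=-\frac12\int_0^\beta\sum_{r\in\Z}D^+_\tau(r)D^+_\tau(r-1)D^+_{\beta-\tau}(-r)D^+_{\beta-\tau}(-r-1)\,d\tau .\label{f3}
\end{align}
Here $f_1$ is the first-order term. The terms $f_2$ and $f_3$ come from the diagrams in which the two vertices are joined by two and by four lines, respectively.

It remains to treat $Z_L^0$. The function $\varphi=\ln[(1-e^{-\beta S\epsilon})/\epsilon]$ is even and periodic, and it is analytic and bounded by $\beta^C$ for $|\Im p|\leq\kappa/2$. Moreover $\prod_{\Lambda^*}\epsilon(p)=\det\nabla^\dagger\nabla=1$ and $\int_{-\pi}^\pi\ln\epsilon\,dp=0$. Poisson summation thus gives
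\[
\ln Z_L^0=-\sum_{p\in\Lambda^*}\varphi(p)=-\frac M2\beta f_0+\frac{\varphi(\pi)}2+\OO(\beta^Ce^{-cR}),\qquad f_0=\frac1\beta\int_{-\pi}^\pi\ln(1-e^{-\beta S\epsilon})\frac{dp}{2\pi}.
\]
We use \eqref{second} for $L=w$ and $L=2w$ and sum the increments in between. The result is $\ln(Z^\D_{2w}/Z_w^\D)=-\beta w\sum_{j=0}^3f_j+\OO_\prec(\kappa^3)$. By Lemma~\ref{lem:int} in the appendix, $\sum_jf_j=f_*+\OO(\kappa^6)$. This proves Proposition~\ref{prop:short}.\hfill\qed

\section{Thermodynamic Limit}\label{sec:limit}

We now show that chains of length $w$ determine $f$ to all orders.

\begin{proposition}\label{prop:limit}
For every $N\geq1$ there are $b,C>0$ such that, for large $\beta$ and all $w\leq L\leq\beta^N$,
\[
\big|\ln(Z^\D_{L+1}/Z^\D_L)+\beta f(\beta,S)\big|\leq C\beta^{-N}\ln\beta .
\]
\end{proposition}

Spin correlations are expected to persist over distances of order $\beta\gg w$, so their decay cannot be used. Instead we use blocks in which all spins are parallel. Such a block separates the chain into two parts which interact only through the direction of the block. If the right end is free, the right part does not depend on this direction. We shall show that two independent chains have such a block at a common place with overwhelming probability, and then exchange their right parts. This is modelled on Doeblin's coupling of Markov chains, see \cite{Li}.

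\step{Step 1. Aligned blocks.} For $\omega\in SU(2)$, let $X^\omega$ be the rotation of an operator $X$ by $\omega$, and let $d\omega$ be the normalized Haar measure. Let $\Pi_I$ be the projection onto $n_y=0$ for all $y\in I$. By Schur's lemma,
\begin{equation}\label{schur}
\cS_I=d_I\int\Pi_I^\omega\,d\omega,\qquad d_I=2S|I|+1 .
\end{equation}
The sharp edges of $\cS_I$ cost too much energy, and we smooth them. Given a center $x$ and an integer $r\geq1$, let $I=[x-3r,x+3r]$, $I'=[x-r,x+r]$ and
\[
\Gamma=\prod_{y\in I}\theta_y^{n_y},\qquad\theta_y=\big[|y-x|/r-2\big]_+,\qquad E=d_{I'}\int\Gamma^\omega d\omega,
\]
with $0^0=1$. The operator $E$ is rotation invariant and acts trivially on the endpoints of $I$. Since $\Pi_I\leq\Gamma\leq\Pi_{I'}$, we have $\frac13\cS_I\leq E\leq1$. Let $H'$ be the sum over the bonds of $I$ with no endpoint in $I'$. It commutes with $\Pi_{I'}$, and $H_I\Gamma=H'\Gamma$.

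As in \cite{N}, we shall regard each spin as the symmetric part of $2S$ spins $\frac12$, whose occupation numbers we denote by $\hat n_u$. Then $h_y=\frac12\sum(1-T_{uv})$, where $T_{uv}$ is the transposition and $u,v$ run over the spins $\frac12$ at $y$ and $y+1$, respectively.

\begin{lemma}\label{lem:smooth}
We have
\[
EH_IE\leq d_{I'}\int(\Gamma H_I\Gamma)^\omega d\omega\leq C(H_I+r^{-2}).
\]
The second inequality also holds with $\Gamma^2$ in place of $\Gamma$.
\end{lemma}

\begin{proof}
For any vectors $\psi,\psi'$,
\[
\langle\psi',H'^{1/2}E\psi\rangle=d_{I'}\int\langle\Pi_{I'}^\omega\psi',H'^{1/2}\Gamma^\omega\psi\rangle\,d\omega .
\]
The Cauchy--Schwarz inequality and \eqref{schur} give the first inequality.

The operator $1-T_{uv}$ is twice the projection onto the singlet. Applying $\vartheta=\theta_y^{\hat n_u}\theta_{y+1}^{\hat n_v}$ to the singlet shows that $\vartheta(1-T_{uv})\vartheta\leq2(1-T_{uv})+2(\theta_y-\theta_{y+1})^2\hat n_v$. Hence
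\[
\Gamma H_I\Gamma\leq\Pi_{I'}\Big(2H'+Cr^{-2}\sum_{y\in I\setminus I'}n_y\Big),
\]
and likewise for $\Gamma^2$. After applying $d_{I'}\int(\,\cdot\,)^\omega d\omega$, the first term becomes $2\cS_{I'}H'\leq2H_I$.

For the second term, consider $X_y=d_{I'}\int(\Pi_{I'}n_y)^\omega d\omega$. It is rotation invariant, and $0\leq X_y\leq2S\cS_{I'}$. On $\ran\cS_{I'}$ it is therefore a function of the total spin of $I'\cup\{y\}$. Its value for maximal spin is its expectation in the state with all spins down, namely
\[
2Sd_{I'}\int_0^1s(1-s)^{2S|I'|}ds=\frac{2S}{d_{I'}+1}\leq \frac1r .
\]
For all other values of the total spin, the operator $|I'|^{-1}\sum_{y'\in I'}(S^2-\vec S_{y'}\cdot\vec S_y)$ is at least $S$. This operator is non-negative, commutes with $\cS_{I'}$, and is at most $CrH_I$ by \eqref{path}. Thus $X_y\leq r^{-1}+CrH_I$. Summing over $y$ completes the proof.
\end{proof}

\step{Step 2. A priori bounds.} Let $\cH(\sigma|\rho)=\Tr\sigma(\ln\sigma-\ln\rho)$ be the relative entropy. Let $\rho$ be the Gibbs state of a Hamiltonian $H$, let $0\leq G\leq1$, and set $\sigma=G\rho G/\Tr\rho G^2$. Then
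\begin{equation}\label{trial}
\cH(\sigma|\rho)\leq-\ln\Tr\rho G^2+\beta\,\frac{\Tr\rho\,(GHG-G^2H)}{\Tr\rho G^2}.
\end{equation}
This follows as in the entropy estimates of \cite{CGS,NS}. The state $\sigma$ has the same spectrum as $\tilde\sigma=\rho^{1/2}G^2\rho^{1/2}/\Tr\rho G^2\leq\rho/\Tr\rho G^2$. By operator monotonicity of the logarithm, $\Tr\sigma\ln\sigma\leq\Tr\tilde\sigma\ln\rho-\ln\Tr\rho G^2$, which is \eqref{trial}.

\begin{lemma}\label{lem:apriori}
With $\mu=e^{-\beta f}$, we have $\beta^{-C}\mu^L\leq Z_L^\D\leq Z_L\leq\beta^C\mu^L$ for all $L\geq1$.
\end{lemma}

\begin{proof}
Submultiplicativity gives $Z_L\geq\mu^L\geq1$. Fix $A\geq0$, and let $\ell=6r+1$ be the largest number of this form with $2(A+1)\ell^2\leq\ell_0^2$. We first show that, for $L>\ell$,
\begin{equation}\label{impl}
Z_{L-\ell}\leq\beta^AZ_L\quad\Longrightarrow\quad Z^\D_{L-3r-1}\geq\beta^{-C}Z_L,
\end{equation}
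with $C$ depending on $A$. Take $I=[1,\ell]$, and let $\rho$ be the Gibbs state of $H_L$. The Peierls--Bogoliubov inequality and \eqref{rough} give
\[
\tfrac12\beta\Tr\rho H_I\leq\ln\big(Z_\ell(\beta/2)Z_{L-\ell}/Z_L\big)\leq(A+1)\ln\beta .
\]
By \eqref{path}, $\Tr\rho\,\cS_I\geq\frac12$. Since $\rho$ is rotation invariant, $\Tr\rho\Gamma^2\geq\Tr\rho\Pi_I\geq1/(2d_I)$.

We apply \eqref{trial} with $G=\Gamma$. Only the part $H_I$ of the Hamiltonian contributes, and
\[
|\Tr\rho\Gamma^2H_I|^2=|\Tr\rho\Gamma^2H'\Pi_{I'}|^2\leq\Tr(\rho\Gamma^2H_I\Gamma^2)\Tr(\rho H'\Pi_{I'}).
\]
By rotation invariance and Lemma~\ref{lem:smooth}, the two traces on the right, as well as $\Tr\rho\Gamma H_I\Gamma$, are at most $Cd_I^{-1}(\Tr\rho H_I+r^{-2})$. Hence $\cH(\sigma|\rho)\leq C\ln\beta$. The state $\sigma$ is supported on $n_{3r+1}=0$, so the Gibbs variational principle gives $Z^\D_{3r}Z^\D_{L-3r-1}\geq\beta^{-C}Z_L$. Since $Z^\D_{3r}\leq\beta$, this proves \eqref{impl}.

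For $\delta>0$, the sequence $z_L=Z_L(\mu e^\delta)^{-L}$ tends to zero, so it has a maximum at some $L$. Take $A=0$. If $L\leq\ell$, then $z_L\leq\beta$. Otherwise $z_{L-\ell}\leq z_L$ implies $Z_{L-\ell}\leq Z_L$. Freezing the middle spin of a chain of length $2L-\ell$ and using \eqref{impl}, we get
\[
Z_{2L-\ell}\geq(Z^\D_{L-3r-1})^2\geq\beta^{-C}Z_L^2 .
\]
Thus $z_L\geq z_{2L-\ell}\geq\beta^{-C}z_L^2$, that is, $z_L\leq\beta^C$. Letting $\delta\to0$ proves the upper bound for all $L$.

The hypothesis in \eqref{impl} therefore holds for all $L>\ell$, with a suitable fixed $A$. This gives the lower bound for all lengths above $\ell$. For $L\leq\ell$ we have $Z_L^\D\geq1\geq\mu^L/\beta$.
\end{proof}

\step{Step 3. Decoupling.} We next show that the bond in the middle of an aligned block can be removed. We write $\|\cdot\|_p$ for the Schatten norms.

\begin{lemma}\label{lem:dec}
Let $I'=[x-r,x+r]\subset[2,L]$ with $1\leq r\leq\beta$. For every $\omega$,
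\[
\big\|\big(e^{-\beta H_L^\D}-e^{-\beta(H_L^\D-h_x)}\big)\Pi_{I'}^\omega\big\|_1\leq\beta^CL^2e^{-cr^2/\beta}Z_L^\D .
\]
\end{lemma}

\begin{proof}
We follow a marked particle in the stirring process that underlies T\'oth's representation \cite{To}. Let $\mathcal U$ be the set of the $2SL$ spins $\frac12$. On their full tensor product, consider
\[
\hat H=\sum_{\{u,v\}}c_{uv}(1-T_{uv})+Sn_1,
\]
where $c_{uv}=\frac12$ for neighboring sites, $c_{uv}=\lambda$ for equal sites, and $c_{uv}=0$ otherwise. The original spin space reduces $\hat H$, and there $\hat H=H_L^\D$. We fix $\lambda$ so large that $\Tr e^{-\beta\hat H}\leq2Z^\D_L$.

We tensor this space with $\ell^2(\mathcal U)$, on which the transpositions act as operators $t_{uv}$, and put
\[
\tilde H=\sum_{\{u,v\}}c_{uv}(1-T_{uv}\otimes t_{uv})+Sn_1\otimes1 .
\]
In the occupation basis, $e^{-\beta\tilde H}$ has non-negative entries. Summing them over the final point in $\mathcal U$ gives the entries of $e^{-\beta\hat H}$. Hence $\Tr e^{-\beta\tilde H}\leq4SLZ_L^\D$.

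We now use the method of Combes and Thomas \cite{CT}. Let $\varrho(u)$ be the distance from the site of $u$ to $x$. For $0\leq\alpha\leq1$ we have $\Re(e^{-\alpha\varrho}\tilde He^{\alpha\varrho})\geq\tilde H-C\alpha^2$, with $C$ independent of $\lambda$ and $L$. Indeed, only the terms that move the point in $\mathcal U$ to a neighboring site are changed. In the real part they are multiplied by $\cosh\alpha$, and their sum has norm at most $2S$. We use $\|e^{-X}\|_p\leq\|e^{-\Re X}\|_p$ (see \cite[Thm.~IX.3.1]{Bh}) and choose $\alpha=cr/\beta$. This gives
\begin{equation}\label{CT}
\|1_{\varrho\leq1}\,e^{-\tau\tilde H}\,1_{\varrho>r}\|_{\beta/\tau}\leq Ce^{-cr^2/\beta}(4SLZ_L^\D)^{\tau/\beta},\qquad0<\tau\leq\beta .
\end{equation}

Define $\Phi\psi=\sum_u\hat n_u^\omega\psi\otimes\delta_u$, so that $\|\Phi\|\leq CL^{1/2}$ and $(T_{uv}\otimes t_{uv})\Phi=\Phi T_{uv}$. Only the boundary term contributes to $\Phi'=\tilde H\Phi-\Phi\hat H$. Thus $\|\Phi'\|\leq C$ and $\Phi'=1_{\varrho>r}\Phi'$. We also have $\Phi\Pi^\omega_{I'}=1_{\varrho>r}\Phi\Pi^\omega_{I'}$, and
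\[
\Phi e^{-\tau\hat H}=e^{-\tau\tilde H}\Phi+\int_0^\tau e^{-(\tau-s)\tilde H}\Phi'e^{-s\hat H}ds .
\]
Since $1-T_{uv}=(1-T_{uv})(\hat n_u^\omega+\hat n_v^\omega)$, we can write $h_x=X1_{\varrho\leq1}\Phi$ with $\|X\|\leq C$. Hence \eqref{CT} and H\"older's inequality yield
\[
\|h_xe^{-\tau H_L^\D}\Pi^\omega_{I'}\|_{\beta/\tau}\leq C\beta L^{3/2}e^{-cr^2/\beta}(Z_L^\D)^{\tau/\beta}.
\]
Up to a sign, the operator in the lemma is $\int_0^\beta e^{-(\beta-\tau)(H^\D_L-h_x)}h_xe^{-\tau H_L^\D}\Pi_{I'}^\omega d\tau$. By Lemma~\ref{lem:apriori}, $\Tr e^{-\beta(H_L^\D-h_x)}=Z_x^\D Z_{L-x}\leq\beta^CZ_L^\D$. Another application of H\"older's inequality completes the proof.
\end{proof}

\step{Step 4. The density of aligned blocks.} From now on
\[
r=\lceil A\sqrt{\beta\ln\beta}\,\rceil,\qquad m=\lfloor w/(7r)\rfloor-1,\qquad x_j=7rj\quad(1\leq j\leq m),
\]
where $A$ is a large constant depending only on $N$ and $S$, to be fixed in Step 6. In the rest of this section the constants written as $C,c$ may depend on $A$, but not on $b$.

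We consider two copies of the chain. Their $j$th blocks are centered at $x_j+1$ in the first copy and at $x_j$ in the second. With $I_j=[x_j-3r,x_j+3r]$, let
\[
\mathbf A=\sum_{j=1}^m\cS_{I_j+1}\otimes\cS_{I_j}.
\]
Let $\rho_L$ be the Gibbs state of $H_L^\D$.

\begin{lemma}\label{lem:dens}
There is an $\eta=e^{-C\sqrt{\ln\beta}}$ such that every state $\sigma$ on two copies of $[1,w]$ satisfies
\[
\Tr\sigma\mathbf A+\cH(\sigma|\rho_w\otimes\rho_w)\geq\eta m-1 .
\]
\end{lemma}

\begin{proof}
Let $\bH$ and $\bK$ be the sums over the two copies of $H_w^\D$ and of $K$, respectively. By the Gibbs variational principle it suffices to show that
\begin{equation}\label{goal}
\Tr e^{-\beta\bH-\mathbf A}\leq e^{1-\eta m}(Z_w^\D)^2.
\end{equation}
We use the results of Section~\ref{sec:short} with $L=w$. The map $U=W(W^\dagger W)^{-1/2}$ is unitary from $\ran P$ to $\ran\Theta$. By Lemmas~\ref{lem:W} and \ref{lem:eff}, $U-JP\prec\kappa$ and $\beta(U^\dagger H_w^\D U-KP)\prec\kappa$.

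Let $\mathbf C_j$ be the projection onto those states of the two Fock spaces in which every boson in the $j$th block of either copy occupies the constant function on that block. Write $\mathbf J=J\otimes J$. The range of $\mathbf J\mathbf C_j$ lies in that of $\cS_{I_j+1}\otimes\cS_{I_j}$, because $J$ intertwines $\sqrt{2S}\sum_{y\in I}a_y^\dagger$ and $\sum_{y\in I}S_y^+$. For a normalized $\psi\in\ran(P\otimes P)$, taking the inner product with $\mathbf J\mathbf C_j\psi$ thus gives
\[
\|(\cS_{I_j+1}\otimes\cS_{I_j})\mathbf J\psi\|\geq\|\mathbf C_j\psi\|-\|(1-\mathbf J^\dagger\mathbf J)\psi\|=\|\mathbf C_j\psi\|-\OO_\prec(\kappa^{1/2}).
\]
Since $m\leq R$, it follows that $(U\otimes U)^\dagger\mathbf A(U\otimes U)\geq\sum_j\mathbf C_j-o(1)$ as forms on $\ran(P\otimes P)$.

With $\boldsymbol\Theta=\Theta\otimes\Theta$ we have $\mathbf A\geq\frac12\boldsymbol\Theta\mathbf A\boldsymbol\Theta-m(1-\boldsymbol\Theta)$. The min--max principle, the Golden--Thompson inequality and \eqref{cut} now give
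\begin{equation}\label{tofree}
\Tr e^{-\beta\bH-\mathbf A}\leq(1+o(1))\Tr e^{-\beta\bK}e^{-\frac12\sum_j\mathbf C_j}+2e^{m-R^2/3}Z_w^\D .
\end{equation}

The Gibbs state of $K$ is a mixture of coherent states. Their amplitude $\varphi\in\ell^2([1,w])$ is a complex Gaussian vector with covariance $(e^{\beta S\nabla^\dagger\nabla}-1)^{-1}$. Hence the covariance of $\nabla\varphi$ is at most $\kappa^2$. Let $X_j$ be the squared $\ell^2$ distance of $\varphi$ from the constants on the $j$th block, summed over the two copies. In a coherent state, the projections $\mathbf C_j$ are independent and have means $e^{-X_j}$. As $1-e^{-1/2}>\frac13$, we obtain
\[
\Tr e^{-\beta\bK}e^{-\frac12\sum_j\mathbf C_j}\leq(Z_w^0)^2\,\mathbb E\,e^{-sY},\qquad Y=\sum_je^{-X_j},\qquad 0\leq s\leq\tfrac13 .
\]

In each copy, $X_j$ is a quadratic form in the gradients within the block. With $\ell=6r+1$, its eigenvalues are $1/\epsilon(\pi k/\ell)\leq\ell^2/k^2$, $1\leq k<\ell$. Therefore
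\[
\mathbb E\,e^{-X_j}\geq\prod_{k\geq1}\big(1+\kappa^2\ell^2/k^2\big)^{-2}\geq e^{-2\pi\kappa\ell}.
\]
Since the blocks are disjoint, $Y$ is a Lipschitz function of a standard Gaussian vector, with constant $C\kappa\ell\sqrt m$. For a function with Lipschitz constant $\Lambda$, Gaussian concentration \cite{Le} states that $\ln\mathbb Ee^{-sY}\leq-s\mathbb EY+\frac12s^2\Lambda^2$. Hence
\[
\ln\mathbb E\,e^{-sY}\leq-m\big(se^{-2\pi\kappa\ell}-Cs^2\kappa^2\ell^2\big).
\]
We have $\kappa\ell\leq C\sqrt{\ln\beta}$, so the optimal $s$ makes this at most $-\eta m$. Together with \eqref{tofree} and $Z_w^\D/Z_w^0\to1$, this proves \eqref{goal}.
\end{proof}

\step{Step 5. A large deviation bound.} Let $\bE_j$ be the tensor product of the operators $E$ of the $j$th blocks in the two copies. These operators commute with one another, $0\leq\bE_j\leq1$, and $\sum_j\bE_j\geq\mathbf A/9$.

\begin{lemma}\label{lem:tail}
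If $b$ is large enough, there is a $t_0\in(0,\frac12]$, depending on $\beta$, such that for all $L,L'\geq w$
\[
\Tr(\rho_L\otimes\rho_{L'})\prod_{j=1}^m(1-t_0\bE_j)\leq\beta^{-N}.
\]
\end{lemma}

\begin{proof}
Let $\rho=\rho_L\otimes\rho_{L'}$. For small $t\geq0$ put
\[
G_j=(1-t\bE_j)^{1/2},\qquad G=\prod_jG_j,\qquad\Psi(t)=\Tr\rho G^2,\qquad\sigma=G\rho G/\Psi(t).
\]
Then $\Psi(t)\geq e^{-2tm}$ and
\begin{equation}\label{deriv}
-\frac d{dt}\ln\Psi(t)=\sum_j\Tr\sigma\frac{\bE_j}{1-t\bE_j}\geq\frac19\Tr\sigma\mathbf A .
\end{equation}
To bound the right side by Lemma~\ref{lem:dens}, we need to control the relative entropy of $\sigma$.

Let $B_j=H_{I_j+1}\otimes1+1\otimes H_{I_j}+r^{-2}$. The last term in \eqref{trial} equals $\beta\sum_j\Tr\sigma(B_j-G_jB_jG_j^{-1})$. Lemma~\ref{lem:smooth} implies $\|B_j^{\pm1/2}\bE_jB_j^{\mp1/2}\|\leq C$. Expanding $G_j^{\pm1}$ in powers of $t$, we get
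\[
G_jB_jG_j^{-1}=B_j^{1/2}(1+\OO(t))B_j^{1/2}.
\]
Let $\sigma_w$ be the restriction of $\sigma$ to the two copies of $[1,w]$, and let $\bH$ be as in the previous proof. Since $\beta r^{-2}\leq1$, the bound \eqref{trial} gives
\[
\cH(\sigma|\rho)\leq Ct\,(m+\beta\Tr\sigma_w\bH).
\]

Write $\Delta=\cH(\sigma_w|\rho_w\otimes\rho_w)$. We drop the bonds $h_w$ and use the subadditivity of the entropy. By Lemma~\ref{lem:apriori}, with $Z_0=1$, this gives
\[
\Delta\leq\cH(\sigma|\rho)+\ln\frac{(Z_w^\D)^2Z_{L-w}Z_{L'-w}}{Z_L^\D Z^\D_{L'}}\leq\cH(\sigma|\rho)+C\ln\beta .
\]
The variational principle at inverse temperature $\beta/2$ and \eqref{rough} give
\[
\beta\Tr\sigma_w\bH\leq2\Delta+4\ln Z_w(\beta/2)\leq2\Delta+Cm\ln^2\beta .
\]
For small $t$, the last three bounds combine to $\Delta\leq C\ln\beta+Ctm\ln^2\beta$.

Choose $t_0=c\eta/\ln^2\beta$ with $c$ small. Since $m\geq cR/\sqrt{\ln\beta}$, we can take $b$ so large that $\eta^2m\geq\ln^4\beta$. For $t\leq t_0$ we then have $\Delta+1\leq\eta m/2$, and Lemma~\ref{lem:dens} yields $\Tr\sigma\mathbf A\geq\eta m/2$. Integrating \eqref{deriv}, we conclude that $\ln\Psi(t_0)\leq-t_0\eta m/18\leq-c\ln^2\beta$.
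\end{proof}

\step{Step 6. Final estimate.} Let $w\leq L,L'\leq\beta^N$, and give the two copies the lengths $L+1$ and $L'$. With $\mathbf F_j=\prod_{i>j}(1-t_0\bE_i)$ we have $1=\mathbf F_0+t_0\sum_{j=1}^m\bE_j\mathbf F_j$. Hence, by Lemma~\ref{lem:tail},
\begin{equation}\label{tele}
Z^\D_{L+1}Z^\D_{L'}\big(1+\OO(\beta^{-N})\big)=t_0\sum_{j=1}^m\Tr\big(e^{-\beta H^\D_{L+1}}\otimes e^{-\beta H^\D_{L'}}\big)\bE_j\mathbf F_j .
\end{equation}
In the $j$th term we write $\bE_j=d_{I'}^2\iint\Gamma^\omega\otimes\Gamma^{\omega'}d\omega\,d\omega'$. Since $\Gamma=\Pi_{I'}\Gamma$, Lemma~\ref{lem:dec} allows us to remove the bond $h_{x_j+1}$ from the first copy and the bond $h_{x_j}$ from the second. By Lemma~\ref{lem:apriori}, the total error in \eqref{tele} is at most $\beta^{C_0+2N-c_0A^2}Z^\D_{L+1}Z^\D_{L'}$, where $C_0,c_0>0$ depend only on $S$. We fix $A$ so that the exponent is below $-N$.

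Each copy now consists of a left and a right part. The operator $\Gamma$ is a product over sites, and $\mathbf F_j$ acts only on the right parts. For fixed $\omega,\omega'$ the trace therefore factorizes. The factor from the left parts does not depend on $L$ or $L'$. The factor from the right parts is
\[
\Tr\big(e^{-\beta H_{L-x_j}}\Gamma_{\rm right}^\omega\otimes e^{-\beta H_{L'-x_j}}\Gamma_{\rm right}^{\omega'}\big)\mathbf F_j ,
\]
where sites are now counted from the cuts, and $\Gamma_{\rm right}$ is the part of $\Gamma$ to the right of the cut. This factor does not depend on $\omega,\omega'$, because both Hamiltonians and $\mathbf F_j$ are invariant under separate rotations of the copies. It is symmetric in $L$ and $L'$, because the blocks have the same positions relative to the cuts in both copies.

We have shown that $Z^\D_{L+1}Z^\D_{L'}$ agrees with a symmetric function of $L,L'$ up to a relative error $\OO(\beta^{-N})$. In other words,
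\[
\ln(Z^\D_{L+1}/Z^\D_L)=\ln(Z^\D_{L'+1}/Z^\D_{L'})+\OO(\beta^{-N}).
\]
We average over $w\leq L'\leq\beta^N$. The right side telescopes, and by Lemma~\ref{lem:apriori} its average is $\ln\mu+\OO(\beta^{-N}\ln\beta)$. This proves Proposition~\ref{prop:limit}.\hfill\qed

\appendix
\section{Evaluation of the Coefficients}

The following lemma shows that $f_0+f_1+f_2+f_3=f_*+\OO(\kappa^6)$.

\begin{lemma}\label{lem:int}
Up to errors $\OO(\kappa^6)$,
\begin{gather*}
f_0=-\frac{S\zeta(\frac32)}{2\sqrt\pi}\kappa^3-\frac{S\zeta(\frac52)}{32\sqrt\pi}\kappa^5,\qquad f_1=\frac{\kappa^4}4,\\
f_2=\frac{\zeta(\frac12)}{8\sqrt\pi S}\kappa^5,\qquad f_3=\frac{\zeta(\frac52)-\zeta(\frac12)}{64\sqrt\pi S}\kappa^5 .
\end{gather*}
\end{lemma}

\begin{proof}
For $f_0$, expand the logarithm and use that
\[
\int_{-\pi}^\pi e^{-t\epsilon(p)}\frac{dp}{2\pi}=(4\pi t)^{-1/2}\Big(1+\frac1{16t}+\OO(t^{-2})\Big).
\]

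In the other terms we rescale momenta by $\kappa$. The contour then becomes $\R+i$, and $\nu(\kappa p)$ converges to $n(p^2)$, where $n(x)=1/(e^x-1)$. The convergence has rate $\OO(\kappa^2)$, with a Gaussian weight, and the same holds for all derivatives. We shall need
\begin{equation}\label{zeta}
\int_{\R+i}n(p^2)\,dp=\int_\R\Big(n(p^2)-\frac1{p^2}\Big)dp=\sqrt\pi\,\zeta(\tfrac12),\qquad\int_{\R+i}p^4n(p^2)\,dp=\tfrac34\sqrt\pi\,\zeta(\tfrac52).
\end{equation}

The odd part of $F_\beta$ contributes half a residue to $D_\beta^+(0)$, and similarly for $D^+_\beta(-1)$. Hence
\[
D_\beta^+(0)=\frac{\kappa^2}2-e_0,\qquad D_\beta^+(-1)=\frac{\kappa^2}2+e_0,\qquad e_0=\frac12\int_{-\pi}^\pi\epsilon\nu\,\frac{dp}{2\pi}=\OO(\kappa^3).
\]
Thus $f_1=\kappa^4/4-e_0^2$. The square bracket in \eqref{f2} equals $i\kappa^2\sin p-e_0\epsilon(p)$. Using $\nu'=-2\beta S\sin p\;\nu(1+\nu)$ and integrating by parts, we find
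\[
f_2=\frac{\kappa^4}{4S}\int_+\nu(p)\cos p\,\frac{dp}{2\pi}+\OO(\kappa^7).
\]
By \eqref{zeta} this has the stated form.

We turn to $f_3$. We parametrize the four momenta as $p_{1,2}=p\pm q$ and $p_{3,4}=p\pm q'$, with $p\in[-\frac\pi2,\frac\pi2]+i\kappa$ and $q,q'\in[-\pi,\pi]$. Write $\nu_j=\nu(p_j)$. The even part in $q$ of $(e^{ip_1}-1)(e^{ip_2}-1)e^{-ip_2}$ is $u(q)=2(\cos p-\cos q)\cos q$. Carrying out the sum over $r$ and the integral over $\tau$ in \eqref{f3} gives
\[
f_3=-\int u(q)u(q')\,\frac{\nu_1\nu_2(1+\nu_3+\nu_4)-\nu_3\nu_4(1+\nu_1+\nu_2)}{4S\cos p\,(\cos q-\cos q')}\,\frac{dp\,dq\,dq'}{(2\pi)^3}.
\]
We define principal values by removing the set $|\cos q-\cos q'|<\delta$ and letting $\delta\to0$. The symmetries $q\leftrightarrow q'$ and $q'\to-q'$ then yield
\begin{equation}\label{f3pv}
f_3=-\frac1{2S}\,\pv\!\int\frac{u(q)u(q')\,\nu_1\nu_2\,(1+2\nu_3)}{\cos p\,(\cos q-\cos q')}\,\frac{dp\,dq\,dq'}{(2\pi)^3}.
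\end{equation}

Consider first the term without $\nu_3$. We have
\[
\int_{-\pi}^\pi\frac{u(q')-u(q)}{\cos q-\cos q'}\,dq'=4\pi(\cos q-\cos p),
\]
so replacing $u(q')$ by $u(q)$ costs $\OO(\kappa^6)$. For a smooth, even and periodic function $F$,
\[
\pv\!\iint\frac{F(q)\,dq\,dq'}{\cos q-\cos q'}=\frac12\iint\frac{F(q)-F(q')}{\cos q-\cos q'}\,dq\,dq'=\pi^2\big(F(0)-F(\pi)\big).
\]
It suffices to check this for $F(q)=\cos kq$, where the integral over $q'$ in the middle expression is $2\pi\sin(kq)/\sin q$. In our case $F=u^2\nu_1\nu_2$, and $F(\pi)$ is exponentially small in $\beta$. The term without $\nu_3$ therefore equals
\begin{equation}\label{two}
-\frac{\kappa^5}{8S}\int_{\R+i}p^4n(p^2)^2\,\frac{dp}{2\pi}+\OO(\kappa^6).
\end{equation}

In the term with $\nu_3$ we can insert a smooth cutoff to $|\Re p_j|\leq\frac1{10}$, $j=1,2,3$, with an exponentially small error. We have
\[
\cos q-\cos q'=2\sin\tfrac{p_3-p_1}2\,\sin\tfrac{p_3-p_2}2,\qquad dp_1dp_2dp_3=2\,dp\,dq\,dq' .
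\]
The removed set is symmetric in each of the real variables $p_3-p_1$ and $p_3-p_2$, so our principal value is the product of the principal values in these variables. After rescaling, the smooth factor converges in Schwartz space at rate $\OO(\kappa^2)$. The term thus equals
\begin{equation}\label{three}
-\frac{\kappa^5}{S}\,\pv\!\int_{(\R+i)^3}\frac{(p_1+p_2-p_3)\prod_{j=1}^3p_jn(p_j^2)}{(p_3-p_1)(p_3-p_2)}\,\frac{dp_1dp_2dp_3}{(2\pi)^3}+\OO(\kappa^7).
\end{equation}
We may replace $p_1+p_2-p_3$ by $\frac13(p_1+p_2+p_3)$. The difference is a multiple of $(p_3-p_1)+(p_3-p_2)$, and it contributes zero by antisymmetry. The numerator is then symmetric, and we can use the Poincar\'e--Bertrand identity
\[
\sum_{\rm cyclic}\pv\frac1{p_3-p_1}\,\pv\frac1{p_3-p_2}=\pi^2\delta(p_1-p_3)\,\delta(p_2-p_3).
\]
(After a Fourier transformation, it says that $s_1s_2+s_2s_3+s_3s_1=-1$ for the signs $s_j$ of three non-zero numbers with sum zero.) The main term in \eqref{three} is therefore $-\frac{\kappa^5}{12S}\int_{\R+i}p^4n(p^2)^3\frac{dp}{2\pi}$.

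We add \eqref{two} and use $2n^3+3n^2=n''-n$ to arrive at
\[
f_3=-\frac{\kappa^5}{24S}\int_{\R+i}p^4\big(n''(p^2)-n(p^2)\big)\frac{dp}{2\pi}+\OO(\kappa^6).
\]
Two integrations by parts give $\int_{\R+i}p^4n''(p^2)\,dp=\frac34\int_{\R+i}n(p^2)\,dp$. The claim now follows from \eqref{zeta}.
\end{proof}

\end{document}
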